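# Infinitely many cyclic n-roots for almost every square-free n

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that the cyclic $n$-roots system has finitely many complex solutions whenever $n$ is square-free. We give an explicit counterexample, and we show that the integers $n$ for which the system has finitely many solutions have density zero. Outside a set of arbitrarily small upper density, the dimension of the solution set is at least a fixed power of $n$.

## 1. Introduction

The variety $\mathcal C_n\subset\mathbb C^n$ of *cyclic $n$-roots*, introduced by Björck [Bj], is defined by

$$\sum_{j\in\mathbb Z_n}z_jz_{j+1}\cdots z_{j+h-1}=0\quad(1\le h<n),\qquad z_0z_1\cdots z_{n-1}=1,$$

where $\mathbb Z_n=\mathbb Z/n\mathbb Z$. This system is a standard benchmark in computational algebraic geometry.

**Conjecture.** *$\mathcal C_n$ is finite if and only if $n$ is square-free.*

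The conjecture is stated in this form in [SV] and [Z, Conjecture 1], where it is attributed to Björck and Saffari [BS].

### Previous results

- Backelin [Ba] proved that $\dim\mathcal C_n\ge d-1$ if $d^2\mid n$.
- Haagerup [H] proved that $\mathcal C_p$ is finite for $p$ prime, with $\binom{2p-2}{p-1}$ points counted with multiplicity.
- Computer calculations show finiteness for $n=6$ and $n=10$, and count the isolated roots for $n=14$; see [FR, §1].
- In August 2026, Zhou [Z] showed that Haagerup's criterion for finiteness fails for every composite $n$. This left the conjecture open.

To our knowledge, no square-free $n$ with $\mathcal C_n$ infinite was known.

### New results

**Theorem A.** *If $n$ is square-free and divisible by every odd prime up to $617$, then $\dim\mathcal C_n\ge6$. In particular, the conjecture is false.*

**Theorem B.** *For every $\eta>0$ there is $\delta>0$ such that $\{n:\dim\mathcal C_n\ge n^\delta\}$ has lower density at least $1-\eta$. In particular, $\mathcal C_n$ is infinite for almost all square-free $n$.*

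For fixed $\delta$, Backelin's bound reaches $n^\delta$ only on a set of density zero. So Theorem B also improves on his bound for almost all integers that are not square-free.

Björck and Saffari's conjecture also has a weaker form [FR, Conjecture 1.1], which asserts finiteness only for the roots with all $|z_j|=1$. Our roots are not unimodular, and we do not settle that form.

### Method

Our reduction loosely resembles one of Benoist [Be, Lemma 2.7]. He solves a different quadratic system, $f\star f(2t)=\lambda f(t)^2$, by expanding both sides in theta functions with characteristics. The addition formula and summation over a subgroup reduce the system to conditions on coefficients in which a continuous parameter no longer occurs. One arithmetic coincidence then yields a whole family of solutions.

We work with characters supported on cosets. The resulting expansion (Lemma 1) is a finite Zak transform. Benoist obtains his coincidence from complex multiplication. We use neither complex multiplication nor modularity, and obtain ours from a pair of interlocking partitions of two groups of coprime orders.

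As in Backelin's families, the parameters rescale pieces that are disjoint in both time and frequency. The local existence result, Lemma 2(a), is due to Haagerup.

## 2. Reduction to conditions on coefficients

Let $K$ be a finite abelian group. For $u,v:K\to\mathbb C$ and a character $\chi$, put
$$\hat u(\chi)=\sum_g u(g)\chi(g),\qquad \check v(\chi)=\sum_g v(g)\overline{\chi(g)}.$$
Call $(u,v)$ a *perfect pair of weight $W$* if $\hat u(\chi)\check v(\chi)=W$ for every $\chi$. Equivalently,

$$\sum_g u(g+h)v(g)=\begin{cases}W,&h=0,\\0,&h\ne0.\end{cases}\tag{1}$$

The *value* of the pair at $g$ is $(u(g),v(g))$, and its *mass* at $g$ is $u(g)v(g)$. The weight is the sum of the masses.

By (1), a perfect pair on a subgroup can be translated to any coset and extended by zero, and it remains perfect. In particular, any pair supported at one point is perfect. *Rescaling* $(u,v)$ to $(tu,t^{-1}v)$ preserves perfection and all masses.

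Call $x:K\to\mathbb C^*$ a *root* if $(x,1/x)$ is perfect. The substitution $z_j=x(j+1)/x(j)$ identifies $\mathcal C_n$ with the roots on $\mathbb Z_n$ modulo scalars.

Now let $G_1,G_2$ be cyclic groups of orders $n_1,n_2$, let $m\ge2$, and assume that $n_1mn_2$ is square-free. Throughout, $\epsilon\in\{1,2\}$ and $\epsilon'=3-\epsilon$. Let $F=m^{-1/2}(e^{2\pi ibc/m})_{b,c\in\mathbb Z_m}$, and let $e_c$ be the standard basis of $\mathbb C^m$.

An *entry* is a pair $(U,V)\in\mathbb C^m\times\mathbb C^m$. We read it in two *frames*:
$$(U^1,V^1)=(U,V),\qquad (U^2,V^2)=(FU,\bar FV).$$

**Lemma 1.** *Let $(U,V)$ be an array of entries indexed by $G_1\times G_2$. Suppose that for every $b\in\mathbb Z_m$:*

- **(P1)** *for each $g_2$, the pair $(U^1_b(\cdot,g_2),V^1_b(\cdot,g_2))$ is perfect of weight $n_1$ on $G_1$;*
- **(P2)** *for each $g_1$, the pair $(U^2_b(g_1,\cdot),V^2_b(g_1,\cdot))$ is perfect of weight $n_2$ on $G_2$.*

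*Then*
$$x(\chi,b,g_2)=n_1^{-1/2}\sum_{g_1}U_b(g_1,g_2)\chi(g_1)$$
*is a root on $\widehat G_1\times\mathbb Z_m\times G_2\cong\mathbb Z_{n_1mn_2}$. The map $U\mapsto x$ is linear and injective.*

*Proof.* Define $y$ by the same formula with $V$ and $\bar\chi$. By (P1), $xy=1$. Every character of the product group has the form
$$\Psi(\chi,b,g_2)=\overline{\chi(g_1)}\,e^{2\pi ibc/m}\,\psi(g_2).$$
Orthogonality of characters gives
$$\hat x(\Psi)=\sqrt{n_1m}\sum_{g_2}U^2_c(g_1,g_2)\psi(g_2),\qquad
\check y(\Psi)=\sqrt{n_1m}\sum_{g_2}V^2_c(g_1,g_2)\overline{\psi(g_2)}.$$
By (P2), their product is $n_1mn_2$. Injectivity is Fourier inversion. ∎

An entry is *pure of type $(\epsilon,c)$* with value $(u,v)\in\mathbb C^2$ if $(U^\epsilon,V^\epsilon)=(ue_c,ve_c)$. In the other frame, its coordinate $b$ is $m^{-1/2}(\omega u,\bar\omega v)$, where the root of unity $\omega$ depends only on $\epsilon,b,c$. This has the following consequence.

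> **(∗)** A perfect pair of weight $mn_{\epsilon'}$, written as pure entries of type $(\epsilon,c)$, gives a perfect pair of weight $n_{\epsilon'}$ in every coordinate of frame $\epsilon'$.

## 3. Four local solutions

**Lemma 2.**

**(a)** *On a group of prime order, any prescribed nonzero masses are the masses of a perfect pair.*

**(b)** *If $|K|\ge2$ and $\mu,M\ne0$, there is a perfect pair on $K$ with mass $\mu$ at a given point and mass $M$ at every other point.*

**(c)** *Let $K=K_0\times\mathbb Z_p$ with $p$ prime and $|K_0|=N$, and let $g_*\in K\setminus K_0$. Suppose that $W,\mu,M$ and*
$$\rho=W/N^2-\mu-(p-2)M$$
*are nonzero. Then there is a perfect pair of weight $W$ on $K$ whose value on $K_0$ is constant, of mass $\mu$, and whose mass is $M$ at every point outside $K_0\cup\{g_*\}$.*

**(d)** *For $c\in\mathbb Z_m$ and $\lambda\in\mathbb C$, there is an entry such that, for both $\epsilon$,*
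$$U_b^\epsilon V_b^\epsilon=n_\epsilon\quad(b\ne c),\qquad U_c^\epsilon V_c^\epsilon=\lambda-(m-1)n_\epsilon.$$

*Proof.* (a) This follows from [H, Lemma 5.1]; we recall the argument. We may assume that the group is $\mathbb Z_p$ and that the mass at $0$ is $1$. Fix $u(0)=v(0)=1$ and consider the polynomial self-map of $\mathbb C^{2p-2}$
$$(u,v)\longmapsto\big((u(j)v(j))_{j\ne0},\ (\hat u(\chi)\check v(\chi))_{\chi\ne1}\big).$$
The omitted product at $\chi=1$ is determined by Parseval's identity $\sum_\chi\hat u\check v=p\sum_j uv$.

Suppose that an unbounded sequence has bounded image. Along a subsequence $\|u\|\|v\|\to\infty$, and $u/\|u\|$, $v/\|v\|$ converge to nonzero functions $u_*,v_*$ with $u_*v_*=0$ and $\hat u_*\check v_*=0$. This contradicts the uncertainty principle [T], which states that $|\operatorname{supp}f|+|\operatorname{supp}\hat f|\ge p+1$ for every nonzero $f$ on $\mathbb Z_p$.

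So the map is proper, and a proper polynomial self-map of $\mathbb C^d$ is surjective. Prescribe the given masses, and prescribe their sum as the value of $\hat u\check v$ at each $\chi\ne1$. Parseval's identity gives the same value at $\chi=1$.

In the remaining parts we use the fact that $t\mapsto\alpha t+\beta/t$ maps $\mathbb C^*$ onto $\mathbb C$ when $\alpha\beta\ne0$.

(b) Take the value $(t,\mu/t)$ at the given point and $(1,M)$ elsewhere. For $h\ne0$, the sum (1) equals $Mt+\mu/t+(|K|-2)M$. Choose $t$ to make this zero.

(c) After a translation by an element of $K_0$, we have $g_*=(0,b)$ with $b\ne0$. By (a), choose a perfect pair $(w,w')$ on $\mathbb Z_p$ with mass $\mu$ at $0$, mass $\rho$ at $b$, and mass $M$ elsewhere. Its weight is $W/N^2$. Put $\xi(k)=1_{k=0}-1/N$ on $K_0$, and
$$u(k,j)=w(j)+t\,\xi(k)1_{j=b},\qquad v(k,j)=w'(j)+Wt^{-1}\xi(k)1_{j=b}.$$
At a character trivial on $K_0$, only the first terms contribute to $\hat u$ and $\check v$. At any other character, only the second terms contribute. In both cases $\hat u\check v=W$.

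The only masses left to arrange are those at $(k,b)$ with $k\ne0$. They all equal
$$\rho+W/N^2-\big(t\,w'(b)+Ww(b)/t\big)/N.$$
Since $W\rho\ne0$, we can choose $t$ to make this $M$.

(d) Put $f=F^{-1}e_c$, and take
$$U=te_c+f,\qquad V=mn_2t^{-1}e_c+mn_1\bar f.$$
The conditions for $b\ne c$ hold because every matrix element of $F$ has modulus $m^{-1/2}$. The sum $\sum_bU_b^\epsilon V_b^\epsilon$ is the same in both frames, and equals
$$m\big(n_1+n_2+n_1\bar f_c\,t+n_2f_c/t\big).$$
Choose $t$ to make this $\lambda$. ∎

## 4. From configurations to families of roots

A *star* is a union of at least two cosets, its *arms*, such that any two arms intersect in the same coset, the *core*, and the core has prime index in each arm. Cosets in a star or a partition may belong to different subgroups.

A *configuration* consists of the following data.

- A finite tree $T$ with bipartition $T_1\sqcup T_2$.
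- For each $\epsilon$, a partition of $G_\epsilon$ into stars $S(v,c)$, indexed by $v\in T_\epsilon$ and *colours* $c\in\mathbb Z_m$, and some cosets called *terminals*.
- For each $v\in T_\epsilon$ and each $c$, a coset $R(v,c)$ of prime size in the other group $G_{\epsilon'}$, called a *rung*, with a bijection matching its points with the arms of $S(v,c)$.

We require three conditions.

- **(C1)** The size $|S(v,c)|$ does not depend on $c$. There is a prime $\ell_\epsilon$ dividing the size of every star and every terminal in $G_\epsilon$.
- **(C2)** For each neighbour $w$ of $v$, the rung $R(v,c)$ meets $S(w,c)$ in exactly one point $r^c_{vw}$. All its other points lie in terminals. For each terminal $C$ and colour $c$, there is exactly one pair $(v,r)$ with $r\in R(v,c)\cap C$.
- **(C3)** For each ordered pair of neighbours $v,w$, the point $r^c_{wv}$ lies outside the core of $S(v,c)$, on the arm matched with $r^c_{vw}$.

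**Proposition 3.** *If a configuration exists, there are linearly independent functions $x_c$, $c\in\mathbb Z_m$, on $\mathbb Z_{n_1mn_2}$ such that $\sum_ct_cx_c$ is a root for every $(t_c)\in(\mathbb C^*)^m$.*

*Proof.* In Steps 1–3 we fix a colour $c$ and omit it from the notation.

A *flag* is a pair $h=(v,r)$ with $r\in R(v)$. Let $K_v$ be the core of $S(v)$, and let $K_h$ be the arm matched with $r$. Each flag has a *port* $g_h\in K_h\setminus K_v$, chosen as follows.

- If $r=r_{vw}$, the flag is *internal*. Its port is $r_{wv}$, and its *opposite* flag is $h'=(w,r_{wv})$.
- Otherwise $r$ lies in a terminal $C_h$, and the flag is *terminal*. Choose its port arbitrarily in $K_h\setminus K_v$.

**Step 1: a flow on the tree.** Attach each terminal as a leaf to the vertex whose rung meets it. By (C2), this gives a tree $\widetilde T$ whose edges at $v\in T$ correspond to the flags at $v$. Say that the vertices in $T_\epsilon$ and the terminals in $G_\epsilon$ lie on *side* $\epsilon$. Give $v\in T$ the *load* $m|S(v)|$, and give a terminal $C$ the load $|C|$. By (C1), the total load on side $\epsilon$ is $n_\epsilon$.

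Let $h$ be a flag at $v\in T_\epsilon$. Delete its edge and consider the component not containing $v$. Let $\alpha_h$ be the load of this component on side $\epsilon'$, and $\beta_h$ its load on side $\epsilon$. Put
$$\phi_h=n_\epsilon\alpha_h-n_{\epsilon'}\beta_h.$$

Summing over the flags at $v$ gives $\sum\alpha_h=n_{\epsilon'}$ and $\sum\beta_h=n_\epsilon-m|S(v)|$. For opposite flags, $\alpha_{h'}=n_\epsilon-\beta_h$ and $\beta_{h'}=n_{\epsilon'}-\alpha_h$. Hence

$$\sum_{h\text{ at }v}\phi_h=mn_{\epsilon'}|S(v)|,\qquad
\phi_h=\phi_{h'}\ \ (h\text{ internal}),\qquad
\phi_h=n_\epsilon|C_h|\ \ (h\text{ terminal}).\tag{2}$$

There are at least two flags at $v$, so $0<\alpha_h<n_{\epsilon'}$. Also $\ell_{\epsilon'}$ divides both $\alpha_h$ and $n_{\epsilon'}$. Since $\gcd(n_1,n_2)=1$, it follows that

$$\ell_{\epsilon'}\mid\phi_h,\qquad n_{\epsilon'}\nmid\phi_h.\tag{3}$$

**Step 2: the local pieces.** For a flag $h$ at $v\in T_\epsilon$, write
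$$W=n_\epsilon,\qquad M=mn_{\epsilon'},\qquad N=|K_v|,\qquad p_h=|K_h|/N,$$
and define
$$\mu_h=\phi_h/N-(p_h-1)M,\qquad \pi_h=W+M-\phi_h,\qquad \rho_h=W/N^2-\mu_h-(p_h-2)M.$$
These three numbers are nonzero. Indeed, by (3), $N\mu_h\equiv\phi_h\not\equiv0\pmod{n_{\epsilon'}}$. Moreover, $\pi_h$ and $N^2\rho_h=W-N\phi_h+N^2M$ are both congruent to $W\not\equiv0\pmod{\ell_{\epsilon'}}$.

Lemma 2 now supplies four kinds of pieces.

1. A *rung pair* on $R(v)$, with mass $\mu_h$ at $r$ for each flag $h=(v,r)$. Since $|S(v)|=N\big(1+\sum_h(p_h-1)\big)$, equation (2) shows that its weight is $\sum_h\mu_h=M$.

2. For each terminal flag $h=(v,r)$, a *terminal pair* on $C_h$, with mass $\pi_h$ at $r$ and mass $W$ elsewhere. By (2), its weight is $\pi_h+(|C_h|-1)W=M$.

3. For each flag $h$, an *arm pair* of weight $W$ on $K_h$. It is constant on $K_v$ with mass $\mu_h$, and has mass $M$ outside $K_v\cup\{g_h\}$. Its mass at the port is therefore
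$$W-N\mu_h-\big(N(p_h-1)-1\big)M=\pi_h.$$

4. For each pair of opposite flags $h,h'$, a *junction entry*, given by Lemma 2(d) with $\lambda=m(n_1+n_2)-\phi_h$. By (2), its coordinate $c$ has mass $\pi_h$ in frame $\epsilon$ and mass $\pi_{h'}$ in frame $\epsilon'$.

**Step 3: matching values.** For each flag $h=(v,r)$ with $v\in T_\epsilon$, we require the following equalities of values.

- The arm pair on the core agrees with the rung pair at $r$.
- If $h$ is terminal, the arm pair at the port agrees with the terminal pair at $r$.
- If $h$ is internal, the arm pair at the port agrees with coordinate $c$ of the junction entry in frame $\epsilon$.

In each case the two values have the same nonzero mass, so rescaling either piece makes them equal. The graph whose vertices are the pieces and whose edges are these requirements is a subdivision of $\widetilde T$, hence a tree. We can therefore meet all the requirements by rescaling successively, moving outward from one piece.

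**Step 4: the array.** Carry out Steps 1–3 for every colour. For $v\in T_1$, a colour $c$ and a flag $h=(v,r)$, do the following.

- Write the arm pair on $K_h\times\{r\}$ as pure entries of type $(1,c)$.
- If $h$ is terminal, write the terminal pair on $\{g_h\}\times C_h$ as pure entries of type $(1,c)$. By Step 3, the two prescriptions at $(g_h,r)$ agree.
- If $h$ is internal, replace the entry at $(g_h,r)=(r^c_{wv},r^c_{vw})$ by the junction entry.

For $v\in T_2$, do the same with the two factors exchanged and with type $(2,c)$. Set all remaining entries to zero.

We check that these prescriptions are consistent. For a fixed $(v,c)$, different flags use different positions, because each port lies on only one arm. If $v\in T_\epsilon$, all positions used by $(v,c)$ have their $G_\epsilon$-coordinate in $S(v,c)$. So different pairs $(v,c)$ on the same side use disjoint positions.

Finally, suppose that $(g_1,g_2)$ is used by both $(v,c)$ and $(w,c')$, with $v\in T_1$ and $w\in T_2$. Then $g_2\in S(w,c')$. Thus $g_2$ is in no terminal, and so $g_2\in R(v,c)$. By (C2), $c'=c$, the vertices are neighbours, and $g_2=r^c_{vw}$. Symmetrically, $g_1=r^c_{wv}$. Both prescriptions place the same junction entry at this position.

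**Step 5: verification.** We check (P2); the proof of (P1) is symmetric. Fix $g_1\in G_1$ and consider the entries on $\{g_1\}\times G_2$. By (C2) and (C3), the only points of a star that lie on a rung are the ports of its internal flags, and each of these lies on exactly one rung. There are three cases.

*Case 1: $g_1\in S(v,c)$ is not the port of an internal flag.* All nonzero entries are pure of type $(1,c)$. They form the rung pair if $g_1$ is in the core, a terminal pair if $g_1$ is a port, and a single value of mass $mn_2$ otherwise. Each of these is a perfect pair of weight $mn_2$, so (∗) applies.

*Case 2: $g_1=r^c_{wv}$ is the port of an internal flag.* The entries come from the arm of the opposite flag $(w,g_1)$. They are pure of type $(2,c)$, except for one junction entry. In frame $2$, coordinate $c$ is that arm pair by Step 3, and it has weight $n_2$. Every other coordinate is supported at the junction, where its mass is $n_2$.

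*Case 3: $g_1$ lies in a terminal $C$.* For each colour $c$, exactly one flag $(w,r)$ has $r\in C$. It contributes pure entries of type $(2,c)$. These form its arm pair, of weight $n_2$, if $g_1=r$, and a single value of mass $n_2$ otherwise. Nothing else contributes to coordinate $c$ of frame $2$.

This proves (P2). In every case, each pair occurring in (P1) or (P2) involves entries of only one colour. Both conditions therefore persist when the entries of each colour $c$ are rescaled by an arbitrary $t_c\in\mathbb C^*$. The parts of $U$ of different colours are nonzero and have disjoint supports, so Lemma 1 completes the proof. ∎

## 5. Constructing configurations

**Lemma 4.** *Let $P,Q,q,q'\ge3$ be pairwise coprime odd integers with $\gcd(q-1,q'-1)=2$. For every odd $r$ with*
$$2(P+Q+qq')\le r\le PQ,$$
*the group $\mathbb Z_{PQqq'}$ can be partitioned into exactly $r$ cosets.*

*Proof.* Put $D=(q-1)(q'-1)$. Write $r=P+a(Q-1)+d$ with $a\ge0$ and $D\le d<D+Q-1$. Then $a\le P$, and $d$ is even. Since $d\ge D$ and $\gcd(q-1,q'-1)=2$, we can write $d=b(q-1)+b'(q'-1)$ with integers $b,b'\ge0$. Moreover $b+b'\le d\le r-d$.

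Split the group into $P$ cosets using the coordinate $\mathbb Z_P$. Split $a$ of these using $\mathbb Z_Q$, which gives $r-d$ cosets in all. Finally, split $b$ of those using $\mathbb Z_q$, and $b'$ others using $\mathbb Z_{q'}$. ∎

Call a product $PQqq'$ as in Lemma 4 *$k$-flexible* if
$$4(P+Q+qq')\le k\le PQ/3.$$
The cyclic group of this order can then be partitioned into $r$ cosets for every odd $r\in[k/2,3k]$.

**Proposition 5.** *Let $k$ be odd. Let $n_0$ be an odd square-free integer which is the product of:*

- *an integer $m\ge3$ and four primes $s_1,s_2,\ell_1,\ell_2$;*
- *six integers $a_{\epsilon,i}\le k/2$, for $\epsilon=1,2$ and $i=0,1,2$, where $a_{\epsilon,i}$ is a product of $s_{\epsilon'}$ primes larger than $m$;*
- *$k$-flexible integers $b_{\epsilon,i}$, for $\epsilon=1,2$ and $0\le i<s_\epsilon$.*

*Then $\dim\mathcal C_{n_0n'}\ge m-1$ for every positive integer $n'$ coprime to $n_0$.*

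*Proof.* We construct a configuration with $n_1mn_2=n_0$.

**The tree.** Take a path $v_0,\dots,v_{3k}$, and attach a leaf $v'_j$ to $v_j$ for $0<j<3k$. Give $v_j$ and $v'_j$ the *label* $j\bmod3\in\{0,1,2\}$. The neighbours of any vertex have distinct labels.

Since $3k$ is odd, each of the pairs $\{v_j,v'_j\}$ and $\{v_0,v_{3k}\}$ has one vertex in each class of the bipartition. Thus $T_\epsilon$ has exactly $k$ vertices of each label $i$. Of these, $(k\pm1)/2$ have degree three and the rest are leaves, so their degrees sum to $2k\pm1$. Consequently, the number $\tau_{\epsilon,i}$ of vertices of $T_{\epsilon'}$ with no neighbour labelled $i$ satisfies

$$\tau_{\epsilon,i}\in\{k-1,k+1\}\quad(i\le2),\qquad \tau_{\epsilon,i}=3k\quad(i\ge3).\tag{4}$$

**The groups.** Fix $\epsilon$. Let $A_i$ and $Z_i$ be cyclic of orders $a_{\epsilon,i}$ and $b_{\epsilon,i}$. Put $H_i=A_i\times Z_i$ for $i\le2$, and $H_i=Z_i$ for $3\le i<s_\epsilon$. Define
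$$G_\epsilon=\mathbb Z_{s_\epsilon}\times\mathbb Z_{\ell_\epsilon}\times H_0\times\dots\times H_{s_\epsilon-1}.$$
Call the first coordinate the *layer*. We will partition layer $i$ using only the coordinate $H_i$. This lets a single rung meet independently prescribed parts in all the layers.

**The partition of $H_i$.** If $i\ge3$, partition $H_i$ into $3k$ cosets, all of them terminals.

If $i\le2$, write $A_i$ as a product of $s_{\epsilon'}$ groups of prime order, numbered $0,\dots,s_{\epsilon'}-1$. For $0\le c<m$, let $X_c\subset A_i$ consist of the points that differ from $(c,\dots,c)$ in at most one coordinate. This is a star whose arm number $j$ is the line in direction $j$.

There are at least three coordinates, so the $X_c$ are disjoint, and no point beginning with $(0,1,2)$ lies in any of them. They all have the same odd size. Hence the number $E$ of points of $A_i$ outside their union is even, and $0<E<k/2$.

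Partition $Z_i$ into $k$ cosets $D_v$, indexed by the vertices $v\in T_\epsilon$ of label $i$. Take the sets $X_c\times D_v$ as stars. The rest of $H_i$ consists of $E$ cosets of $Z_i$. Subdivide one of them into $\tau_{\epsilon,i}-E+1$ cosets. This is possible because, by (4), that number is odd and lies in $[k/2,3k]$. These cosets and the $E-1$ undivided ones are the terminals.

For every $i$, the group $H_i$ now has exactly $\tau_{\epsilon,i}$ terminals. Assign them bijectively to the vertices of $T_{\epsilon'}$ with no neighbour labelled $i$.

**The partition of $G_\epsilon$.** Lift each part $Y$ of $H_i$ to the set of points of layer $i$ whose $H_i$-coordinate lies in $Y$. Cosets lift to cosets, stars lift to stars, and the lifts partition $G_\epsilon$. Let $S(v,c)$ be the lift of $X_c\times D_v$. Its size does not depend on $c$, and every part is invariant under $\mathbb Z_{\ell_\epsilon}$. Thus (C1) holds.

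**The rungs.** Let $w\in T_{\epsilon'}$ have label $j$, and let $c$ be a colour. For each $i$, choose $y_i\in H_i$ as follows.

- If $w$ has a neighbour $v$ of label $i$, choose $y_i$ on arm number $j$ of $X_c\times D_v$, outside the core.
- Otherwise, choose $y_i$ in the terminal of $H_i$ assigned to $w$.

Put
$$R(w,c)=\mathbb Z_{s_\epsilon}\times\{(0,y_0,\dots,y_{s_\epsilon-1})\}.$$
Match its point in layer $i$ with arm number $i$ of $S(w,c)$, which has $s_\epsilon$ arms.

Condition (C2) holds by construction. For (C3), let $v$ be a neighbour of $w$. The star $S(w,c)$ lies in layer $j$, so $r^c_{vw}$ is matched with arm number $j$ of $S(v,c)$. We placed $r^c_{wv}$ on exactly this arm, outside the core.

**Conclusion.** Proposition 3 gives roots $\sum_ct_cx_c$ on $\mathbb Z_{n_0}$. Take their tensor products with a fixed root on $\mathbb Z_{n'}$, for example $j\mapsto e^{2\pi ij^2/n'}$ for odd $n'$ or $j\mapsto e^{\pi ij^2/n'}$ for even $n'$. These products are roots on $\mathbb Z_{n_0n'}$. We obtain an injective morphism $(\mathbb C^*)^m/\mathbb C^*\to\mathcal C_{n_0n'}$, so the dimension is at least $m-1$. ∎

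## 6. Proof of Theorem A

In Proposition 5, take
$$s_1=3,\quad s_2=5,\quad m=7,\quad \ell_1=109,\quad \ell_2=113,\quad k=10^{10}+1.$$

Divide the fifteen primes in $[11,67]$ into three groups of five, whose products are the $a_{1,i}$. Divide the nine primes in $[71,107]$ into three groups of three, whose products are the $a_{2,i}$. All six products are at most $67^5<k/2$.

We need eight flexible integers $PQqq'$. For $(q,q')$ use the twin primes
$$(137,139),\ (149,151),\ (179,181),\ (191,193),\ (197,199),\ (227,229),\ (239,241),\ (269,271).$$
Each pair satisfies $\gcd(q-1,q'-1)=2$. There are thirty-two primes in $[421,617]$. Multiply them in pairs to obtain the sixteen numbers $P,Q$. Then
$$PQ\ge421^4>3k,\qquad 4(P+Q+qq')\le4(2\cdot617^2+271^2)<k.$$

The resulting $n_0$ is a product of distinct odd primes up to $617$. It divides $n$, and $n/n_0$ is coprime to $n_0$ because $n$ is square-free. Hence $\dim\mathcal C_n\ge6$. ∎

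## 7. Proof of Theorem B

Fix $\eta>0$. Write $p\,\|\,n$ if $p\mid n$ and $p^2\nmid n$.

**Small primes.** Call a set of odd primes *adequate* if it contains primes $s_1,s_2,\ell_1,\ell_2$ and $s_1+s_2$ pairs $(q,q')$ with $\gcd(q-1,q'-1)=2$, all these primes being distinct.

Form a random set by including each odd prime $p$ independently with probability $1/p-1/p^2$. By Dirichlet's theorem, the reciprocals of the primes in any reduced residue class have divergent sum. By the Borel–Cantelli lemma, the random set almost surely contains infinitely many primes in every such class. It is then adequate, since $q'\equiv-1\pmod{q-1}$ implies $\gcd(q-1,q'-1)=2$.

Choose an integer $B$ such that the part of the random set up to $B$ is adequate with probability greater than $1-\eta/2$. By the Chinese remainder theorem, this probability is the density of the integers $n$ for which $\{3\le p\le B:p\,\|\,n\}$ is adequate.

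**Large primes.** We use Turán's second moment method. Put $L=6B+1$. Cut each of the intervals $(1,2]$ and $(3B,4B]$ into $L$ equal parts, obtaining intervals $I_1,\dots,I_{2L}$. By Mertens' theorem, there are constants $\sigma_i>0$ such that
$$\sum_{p:\ \log p/\log X\in I_i}\frac1p\longrightarrow\sigma_i\qquad(X\to\infty).$$
Let $\mathcal D(X)$ be the set of products of one prime from each of these $2L$ ranges. Put
$$\kappa=\prod_i\sigma_i,\qquad\kappa'=\prod_i(\sigma_i+\sigma_i^2),$$
and fix an integer $J$ with $\kappa'/(J\kappa^2)<\eta/2$.

For large $Y$, put $X_j=Y^{\delta(4B)^j}$ for $1\le j\le J$. Here $\delta>0$ is fixed, and small enough that every element of $\mathcal D=\bigcup_j\mathcal D(X_j)$ is at most $Y^{1/3}$. Different values of $j$ involve disjoint sets of primes.

Let $\nu(n)$ count the divisors of $n$ in $\mathcal D$. For $n$ chosen uniformly in $[1,Y]$, as $Y\to\infty$,
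$$\mathbb E\,\nu=\sum_{d\in\mathcal D}\frac1d+O(Y^{-2/3})\longrightarrow J\kappa,$$
$$\mathbb E\,\nu^2=\sum_{d,d'\in\mathcal D}\frac1{\operatorname{lcm}(d,d')}+O(Y^{-1/3})\longrightarrow J(J-1)\kappa^2+J\kappa'.$$
By Chebyshev's inequality, the proportion of $n\le Y$ with $\nu(n)=0$ is at most $\eta/2+o(1)$. Also, only $o(Y)$ integers up to $Y$ are divisible by the square of a prime exceeding $X_1$.

**Conclusion.** At least $(1-\eta-o(1))Y$ integers $n\le Y$ therefore have both of the following properties.

- The set $\{3\le p\le B:p\,\|\,n\}$ is adequate.
- For some $X=X_j$, there are $L$ primes $p\,\|\,n$ in $(X,X^2]$, and another $L$ in $(X^{3B},X^{4B}]$.

Fix such an $n$. Take $s_\epsilon$, $\ell_\epsilon$ and the pairs $(q,q')$ from the adequate set. Let $m$ be the smallest of the $L$ primes in $(X,X^2]$. The remaining $6B\ge3(s_1+s_2)$ primes in that range suffice to form the six integers $a_{\epsilon,i}$, each at most $X^{2B}$. Take the $2(s_1+s_2)\le L$ numbers $P,Q$ to be distinct primes from the second range. Finally, choose an odd $k\in[X^{5B},X^{5B}+2]$.

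For large $Y$ we have $X>B$, and
$$a_{\epsilon,i}\le k/2,\qquad 4(P+Q+qq')\le k\le X^{6B}/3\le PQ/3.$$
The product $n_0$ of all the chosen primes is coprime to $n/n_0$. Proposition 5 gives
$$\dim\mathcal C_n\ge m-1\ge X_1-1\ge Y^\delta\ge n^\delta.$$

This proves the first assertion. Letting $\eta\to0$ shows that the integers $n$ with $\mathcal C_n$ finite have density zero. The square-free integers have positive density, so the second assertion follows. ∎

**Remark.** If one of the roots in Proposition 3 were unimodular, we would have $V=\bar U$ in Lemma 1, and all masses would be nonnegative. The arm pairs would then force both $n_1\ge mn_2$ and $n_2\ge mn_1$, which is impossible. The unimodular form of the conjecture therefore needs a different argument. We have also made no attempt to find the least square-free $n$ for which $\mathcal C_n$ is infinite.

## References

[Ba] J. Backelin, *Square multiples n give infinitely many cyclic n-roots*, Reports, Matematiska Institutionen, Stockholms Universitet, 1989.

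[Be] Y. Benoist, *Convolution and square in abelian groups II*, arXiv preprint, August 2022.

[Bj] G. Björck, *Functions of modulus 1 on $Z_n$ whose Fourier transforms have constant modulus, and "cyclic n-roots"*, in Recent Advances in Fourier Analysis and Its Applications, Kluwer, 1990.

[BS] G. Björck and B. Saffari, *New classes of finite unimodular sequences with unimodular Fourier transforms. Circulant Hadamard matrices with complex entries*, C. R. Acad. Sci. Paris Sér. I 320 (1995), 319–324.

[FR] H. Führ and Z. Rzeszotnik, *On biunimodular vectors for unitary matrices*, arXiv:1506.06738.

[H] U. Haagerup, *Cyclic p-roots of prime length p and related complex Hadamard matrices*, arXiv:0803.2629.

[SV] J. Sommars and J. Verschelde, *Computing pretropisms for the cyclic n-roots problem*, arXiv:1602.07348.

[T] T. Tao, *An uncertainty principle for cyclic groups of prime order*, Math. Res. Lett. 12 (2005), 121–127.

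[Z] W. Zhou, *Number of cyclic n-roots and disjointness of time-frequency supports*, arXiv:2608.06335.
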